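\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\dd}{\mathsf d}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\D}{\Delta}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Partial regularity for inhomogeneous NS equations]
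{Partial regularity of weak solutions to 2D incompressible inhomogeneous Navier-Stokes equations with variable viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a partial regularity theorem for Lions weak solutions of the 2D inhomogeneous Navier-Stokes equations with density-dependent viscosity. Neither the velocity nor the variation of the viscosity is assumed to be small. For smooth decaying data without vacuum, the density and the velocity of every weak solution remain $C^\infty$ in space for all time, outside a compact set of measure zero. For density patches, the interface between the two fluids keeps measure zero.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the regularity of the weak solutions of
\begin{equation}\label{INS}
\left\{\begin{array}{l}
\pa_t\rho+\dive(\rho u)=0,\qquad (t,x)\in\R^+\times\R^2,\\
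\pa_t(\rho u)+\dive(\rho u\otimes u)-\dive\bigl(\mu(\rho)\cM(u)\bigr)+\na\Pi=0,\\
\dive u=0,\qquad (\rho,u)|_{t=0}=(\rho_0,u_0).
\end{array}\right.
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the pressure $\Pi$ of an incompressible mixture. We write $\cM(u)=\na u+\na^Tu$, and the viscosity $\mu$ is any smooth positive function on $[0,\infty)$.

For constant $\mu$, the two-dimensional problem is globally well-posed for large data. This goes back to Lady\v zenskaja and Solonnikov \cite{LS} and Danchin \cite{Dan}; see Hao, Shao, Wei and Zhang \cite{HSWZ} for densities which are only bounded.

When $\mu$ depends on $\rho$, Lions \cite{Lions} constructed global weak solutions of finite energy, and left their regularity open. The global regularity results obtained since then rest on a smallness condition.
\begin{itemize}
\item Desjardins \cite{Des} propagated the $H^1$ norm of the velocity when $\mu(\rho_0)$ is uniformly close to a constant. Peng and Wang \cite{PW} recently treated $L^2$ velocities and other domains under the same condition.
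\item Huang and Paicu \cite{HP} proved time decay in this regime. They used it to obtain $\na u\in L^1(\R^+;B^0_{\infty,2})$ and to propagate the regularity of the density, when the variation of $\mu(\rho_0)$ is small in terms of the data. Abidi and Zhang \cite{AZ} and Huang and Wang \cite{HW} proved related global results.
\item Paicu and Zhang \cite{PZ} and Gancedo and Garc\'ia-Ju\'arez \cite{GG} treated interfaces with a small viscosity jump. Liao and Zimmermann \cite{LZ} allowed large jumps, under a scaling invariant smallness condition on the data.
\end{itemize}
Without smallness there is no bound for $\na u$ in $L^1_t(L^\infty)$, so the density may become rough. A rough viscosity then acts on the velocity everywhere, since the equations are nonlocal. To our knowledge, the literature does not even guarantee that the density of a weak solution with large smooth data stays continuous on some open set. We shall prove that singularities, if they form, stay confined forever to a closed set of measure zero.

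Throughout the paper we assume that
\begin{equation}\label{data}
0<\rho_*\le\rho_0\le\rho^*<\infty,\qquad u_0\in H^1(\R^2),\qquad \dive u_0=0 .
\end{equation}
By a \emph{weak solution} we mean a pair
\[
\rho\in L^\infty(\R^+\times\R^2),\qquad u\in L^\infty(\R^+;L^2)\cap L^2(\R^+;\dot H^1)
\]
which solves \eqref{INS} in the sense of distributions, the momentum equation being tested against divergence-free fields. Such a solution exists by \cite{Lions}. We shall see that $u$ is locally integrable in time with values in bounded continuous functions. A \emph{trajectory} is an absolutely continuous solution of $\ga'(t)=u(t,\ga(t))$. For estimates on the whole half-line we also assume that
\begin{equation}\label{loc}
\rho_0-1\in L^2(\R^2),\qquad u_0\in L^1(\R^2).
\end{equation}
Our main result is the following.

\begin{thm}\label{thm1}
Let $\rho_0\in C^\infty\cap W^{1,\infty}(\R^2)$ and $u_0\in C^\infty(\R^2)$ satisfy \eqref{data} and \eqref{loc}. Let $(\rho,u)$ be any weak solution of \eqref{INS}. Then there is a compact set $\Sigma\subset\R^2$ of measure zero with the following properties.
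\begin{enumerate}
\item Exactly one trajectory $X(\cdot,a)$ starts from each $a\notin\Sigma$. For every $t\ge0$, the set $\Sigma_t=\R^2\setminus X(t,\R^2\setminus\Sigma)$ is compact and has measure zero.
\item The set $\cR=\{(t,x):x\notin\Sigma_t\}$ is open in $[0,\infty)\times\R^2$. On $\cR$, the functions $\rho$, $u$ and all their space derivatives are continuous.
\item For every compact set $K\subset\R^2\setminus\Sigma$,
\[
\int_0^\infty\|\na u(t)\|_{L^\infty(X(t,K))}\,dt+\sup_{t\ge0}\|\na\rho(t)\|_{L^\infty(X(t,K))}<\infty .
\]
\item There are $p>2$ and $C,r_0>0$ such that
\begin{equation}\label{mink}
\sup_{t\ge0}\,\bigl|\{x:\dist(x,\Sigma_t)\le r\}\bigr|\le C|\ln r|^{-p}\qquad\text{for }0<r\le r_0 .
\end{equation}
\end{enumerate}
\end{thm}

\begin{rmk}
The theorem plays for \eqref{INS} the role that the partial regularity theory of Scheffer \cite{Sche} and Caffarelli, Kohn and Nirenberg \cite{CKN} plays for the 3D Navier-Stokes equations. The obstruction is of a different kind here. It lies in the transport equation, which has no smoothing effect, so regularity at a point depends on the whole history of the particle. No local energy inequality is required. Part (3) is a large data counterpart of the global estimate of \cite{HP}, for more regular data.
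\end{rmk}

\begin{rmk}
Sobolev bounds on $u$ cannot give such a result by themselves. Take $u=(f(x_2),0)$, where $f'$ belongs to every $L^q$, $q<\infty$, and is unbounded on every interval. This field carries $2+\sin x_1$ to a function which is Lipschitz on no open set. See \cite{ACM} for more severe losses. We do not decide whether $\Sigma$ is empty, and we do not prove uniqueness. We do not claim that $u$ is smooth in time.
\end{rmk}

Theorem \ref{thm1} follows from two local results. Let $0<T\le\infty$. For a trajectory $\ga$ on $[0,T)$ and $\delta\ge0$, we measure the strain seen by $\ga$ at scales larger than $\delta$ by
\begin{equation}\label{VG}
V_\delta^\ga(t)=\sup_{y\ne\ga(t)}\frac{|u(t,y)-u(t,\ga(t))|}{|y-\ga(t)|+\delta},\qquad G_\delta(\ga)=\int_0^TV^\ga_\delta(t)\,dt .
\end{equation}
The condition $G_0(\ga)<\infty$ concerns a single particle. The first result shows that it is nevertheless an open condition.

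\begin{thm}\label{thm2}
Let $(\rho,u)$ be a weak solution with data \eqref{data}, and let $\rho_0$ be locally Lipschitz on an open set $U$. Let $0<T\le\infty$, and assume \eqref{loc} if $T=\infty$. Denote by $\cO$ the set of points of $U$ from which starts a trajectory with $G_0(\ga)<\infty$.
\begin{enumerate}
\item There is $c_0>0$, depending only on $\rho_*$, $\rho^*$, $\mu$ and $\|u\|_{L^4(\R^+\times\R^2)}$, such that $a\in\cO$ whenever a trajectory starting from $a\in U$ satisfies
\[
\liminf_{r\to0}\frac{G_r(\ga)}{|\ln r|}<c_0 .
\]
\item The set $\cO$ is open, and $|U\setminus\cO|=0$.
\item Exactly one trajectory $X(\cdot,a)$ starts from each $a\in\cO$. The maps $X(t,\cdot)$ are injective and open on $\cO$, and
\[
\cR=\{(t,X(t,a)):0\le t<T,\ a\in\cO\}
\]
is open in $[0,T)\times\R^2$. On $\cR$ the density is given by $\rho(t,X(t,a))=\rho_0(a)$, and for every compact $K\subset\cO$,
\begin{equation}\label{lip}
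\int_0^T\|\na u(t)\|_{L^\infty(X(t,K))}\,dt+\sup_{0\le t<T}\|\na\rho(t)\|_{L^\infty(X(t,K))}<\infty .
\end{equation}
\end{enumerate}
\end{thm}

\begin{thm}\label{thm3}
In the situation of Theorem \ref{thm2}, assume that $\rho_0$ and $u_0$ are $C^\infty$ on $U$. Then $\rho$, $u$ and all their space derivatives are continuous on $\cR$.
\end{thm}

Outside $U$ the density is only bounded, so these results apply to two immiscible fluids. In the weak theory of such flows \cite{NP,Lions}, the fluids only occupy measurable sets. We show that no mixing zone appears, whatever the two viscosities are.

\begin{thm}\label{thm4}
Let $D\subset\R^2$ be open with $|\pa D|=0$. Let $\rho_0=\rho_1$ on $D$ and $\rho_0=\rho_2$ elsewhere, with constants $\rho_1,\rho_2>0$, and let $u_0\in H^1$ be divergence-free. For every weak solution and every $t\ge0$, there are disjoint open sets $D_1(t)$, $D_2(t)$ such that $\rho(t)=\rho_i$ almost everywhere on $D_i(t)$, and $\R^2\setminus(D_1(t)\cup D_2(t))$ has measure zero.
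\end{thm}

The proof starts from a small global gain: $\na u\in L^p$ for some $p>2$. We obtain it by adapting to a transported density the method of Auscher, Bortz, Egert and Saari \cite{ABES1}, which combines Kaplan's hidden coercivity \cite{Kap} with \v Sne\u\i berg's theorem. Time decay follows from the Fourier splitting of Schonbek and Wiegner \cite{Scho,Wie}, as in \cite{HP}. The maximal function argument of Caravenna and Crippa \cite{CC}, a pointwise form of that of Crippa and De Lellis \cite{CDL}, then gives $G_0<\infty$ for almost every particle.

The main new step passes from almost every particle to an open set. It is an induction on scales, carried out along one trajectory and on the whole time interval at once. If $G_\delta(\ga)$ is bounded, then near $\ga$ the density looks Lipschitz at all scales larger than $\delta$. The momentum equation turns this into a bound for $G_{\delta/2}(\ga)$, in which the contribution of the small scales carries a small factor. No a priori smoothness is used, and this is why every weak solution is covered.

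\medskip
\noindent{\bf The organization of the paper.} Section 2 gathers the tools. Section 3 contains the global estimates of the velocity. Theorems \ref{thm2} and \ref{thm3} are proved in Sections 4 and 5. In Section 6 we deduce Theorems \ref{thm1} and \ref{thm4}.

\medskip
\noindent{\bf Notation.} We write $f\lesssim g$ for $f\le Cg$. Unless stated otherwise, $C$ may depend on the solution and on $T$, but not on frequencies, scales or trajectories. The norm of $L^q(\R\times\R^2)$ is $\|\cdot\|_q$. We denote the Leray projector by $\PP$, and we set $D_t=\pa_t+u\cdot\na$ and $\dd_\sigma v(t)=v(t)-v(t-\sigma)$. Our convention is $\dive(v\otimes u)=\sum_j\pa_j(u_jv)$.

\section{Preliminaries}

We use the Littlewood-Paley operators $\D_k=\varphi(2^{-k}D)$ and $S_k=\chi(2^{-k}D)$, $k\in\mathbb Z$, of \cite{BCD}, so that $\mathrm{Id}=S_j+\sum_{k\ge j}\D_k$. We write $\cC^s=B^s_{\infty,\infty}(\R^2)$. For an integer $n$, which may be taken as large as needed, we set
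\[
\cK_k[f](x)=\int_{\R^2}4^k(1+2^k|x-y|)^{-n}|f(y)|\,dy .
\]
Note that $\cK_k[\D_kf]\lesssim\cK_k[f]$.

\begin{lem}\label{prod}
Let $0<\al<1$, $s\ge\al$, $f\in W^{1,\infty}\cap\cC^s$ and $w\in\cC^s$. For $k\ge0$,
\begin{align*}
\|\D_k(fw)-f\D_kw-w\D_kf\|_{L^\infty}&\lesssim2^{-k(s+\al)}\|f\|_{W^{1,\infty}\cap\cC^s}\|w\|_{\cC^s},\\
\|\D_k(f\na w)-f\D_k\na w\|_{L^\infty}&\lesssim2^{-k(s+\al-1)}\|f\|_{W^{1,\infty}\cap\cC^s}\|w\|_{\cC^s}.
\end{align*}
\end{lem}

\begin{proof}
Normalize the two norms to $1$ and use Bony's decomposition $fw=T_fw+T_wf+R(f,w)$. For $|l-k|\le4$, the value of $\D_k(S_{l-1}f\D_lw)-f\D_k\D_lw$ at $x$ is the integral of the kernel of $\D_k$ against $(S_{l-1}f(y)-f(x))\D_lw(y)$. It is thus $O(2^{-k\al}\|f\|_{\cC^\al}\|\D_lw\|_{L^\infty})$. This bounds $\D_kT_fw-f\D_kw$, and in the same way $\D_kT_wf-w\D_kf$ and $\D_kT_f\na w-f\D_k\na w$. The remaining terms $\D_kR(f,w)$, $\D_kR(f,\na w)$ and $\D_kT_{\na w}f$ are bounded respectively by
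\[
C\sum_{l\ge k-4}2^{-l(\al+s)},\qquad C\sum_{l\ge k-4}2^{-l}2^{l(1-s)},\qquad C2^{k(1-\al)}2^{-ks}.\qedhere
\]
\end{proof}

On $\R\times\R^2$ we consider the operator $A=1+|\pa_t|-\D$, with symbol $1+|\xi_0|+|\xi|^2$, and its square function
\[
\cS f=\Bigl(\int_0^\infty|A^{1/2}e^{-sA}f|^2\,ds\Bigr)^{1/2}.
\]

\begin{lem}\label{lemA}
Let $1<q<\infty$. The operators $\cS$, $\pa_tA^{-1}$, $A^{-1/2}$ and $\na A^{-1/2}$ are bounded on $L^q(\R^3)$. Moreover
\begin{equation}\label{sob}
\|\dd_\sigma A^{-1/2}f\|_q\lesssim\sigma^{1/2}\|f\|_q,\qquad
\|A^{-1/2}f\|_{q^*}\lesssim\|f\|_q\quad\text{if }\ \frac1{q^*}=\frac1q-\frac14>0 .
\end{equation}
\end{lem}

\begin{proof}
The first statement follows from the Marcinkiewicz multiplier theorem, in its scalar and Hilbert space valued forms. The kernel $k_s$ of $e^{-sA}$ is $e^{-s}$ times the product of a Poisson kernel in $t$ and a heat kernel in $x$. Hence $\|k_s\|_1\le1$, $\|k_s\|_\infty\lesssim s^{-2}$ and $\|\dd_\sigma k_s\|_1\lesssim\min(1,\sigma/s)$. The kernel of $A^{-1/2}$ is a multiple of $\int_0^\infty s^{-1/2}k_s\,ds$. It therefore belongs to $L^{4/3,\infty}$, and its image by $\dd_\sigma$ has $L^1$ norm $O(\sigma^{1/2})$. Young's inequalities give \eqref{sob}.
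\end{proof}

Let $L^q_{\rm div}$ be the space of fields in $L^q(\R\times\R^2)$ which are divergence-free in $x$. These spaces form a complex interpolation scale. We need the following case of \v Sne\u\i berg's theorem \cite{Sn}; see \cite{ABES2} for its quantitative form and for the consistency of the inverses.

\begin{lem}\label{sneiberg}
Let $\cT$ be a linear operator which is bounded on $L^q_{\rm div}$ for $\frac32\le q\le3$ and invertible on $L^2_{\rm div}$, all these norms and that of the inverse being at most $K$. Then there is $p\in(2,3)$, depending only on $K$, such that $\cT$ is invertible on $L^p_{\rm div}$. The norm of the inverse is bounded in terms of $K$, and the two inverses agree on $L^2_{\rm div}\cap L^p_{\rm div}$.
\end{lem}

From now on $(\rho,u)$ is a weak solution with data \eqref{data}. By Ladyzhenskaya's inequality, $u\in L^4(\R^+\times\R^2)$. By DiPerna and Lions \cite{DL}, there is a flow $X$ such that $X(\cdot,a)$ is a trajectory starting from $a$ for almost every $a$. For every $t$, the map $X(t,\cdot)$ preserves Lebesgue measure and
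\begin{equation}\label{DL}
\rho(t,X(t,a))=\rho_0(a)\quad\text{for almost every }a .
\end{equation}
In particular $\rho_*\le\rho\le\rho^*$. We extend the solution by $\rho=\rho_0$ and $u=0$ for $t<0$, and trajectories by $\ga(t)=\ga(0)$. The continuity equation then holds on $\R\times\R^2$. So does the momentum equation, with the source $\rho_0u_0\,\delta_{t=0}$.

The next lemma freezes the coefficients. It is important that the momentum, and not the velocity, is differentiated in time.

\begin{lem}\label{duh}
For $\bar\rho\in[\rho_*,\rho^*]$ and $\bar u\in\R^2$, set $\nu=\mu(\bar\rho)/\bar\rho$ and
\begin{equation}\label{gF}
g=(\rho-\bar\rho)(u-\bar u),\qquad F=\bigl(\mu(\rho)-\mu(\bar\rho)\bigr)\cM(u)-\rho(u-\bar u)\otimes u .
\end{equation}
For $t>0$ outside a null set which does not depend on $(\bar\rho,\bar u)$, and for all $k$,
\begin{multline}\label{duh1}
\bar\rho\D_ku(t)=e^{\nu t\D}\D_k\PP(\rho_0u_0)-\D_k\PP g(t)\\
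+\int_0^\infty e^{\nu\sigma\D}\D_k\PP(\dive F-\nu\D g)(t-\sigma)\,d\sigma .
\end{multline}
Consequently, for some $c>0$ and every $x$,
\begin{multline}\label{duh2}
|\D_ku(t,x)|+2^{-k}|\na\D_ku(t,x)|\lesssim e^{-c4^kt}\cK_k[\D_k(\rho_0u_0)](x)+\cK_k[\D_kg(t)](x)\\
+\int_0^\infty4^ke^{-2c4^k\sigma}\,\cK_k\bigl[|\D_kg|+2^{-k}|\D_kF|\bigr](t-\sigma,x)\,d\sigma .
\end{multline}
\end{lem}

\begin{proof}
Let $z=\D_k\PP(\rho(u-\bar u))=\bar\rho\D_ku+\D_k\PP g$. Subtract $\bar u$ times the continuity equation from the momentum equation, and apply $\D_k\PP$. Since $\mu(\bar\rho)\D\D_ku=\nu\D(z-\D_k\PP g)$, we get
\[
\pa_tz-\nu\D z=\D_k\PP(\dive F-\nu\D g)+\D_k\PP(\rho_0u_0)\,\delta_{t=0}.
\]
The function $z$ is bounded and spectrally localized, so Duhamel's formula from $-\infty$ gives \eqref{duh1}. It holds at all times at which $\PP(\rho u)$ agrees with its weakly continuous representative.

Write $\D_k=\tilde\D_k\D_k$, where $\tilde\D_k$ has its symbol in a slightly larger annulus. The kernel of $(2^{-k}\pa)^\beta e^{\nu\sigma\D}\tilde\D_k\PP$ is bounded by $C4^ke^{-2c4^k\sigma}(1+2^k|y|)^{-n}$, as in \cite[Lemma 2.4]{BCD}. This gives \eqref{duh2}.
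\end{proof}

\section{Global estimates of the velocity}

We begin with a linear estimate. It uses only the bounds on $\rho$, the continuity equation and the $L^4$ norm of $u$.

\begin{prop}\label{meyers}
There are $p\in(2,3)$ and $C$, depending only on $\rho_*$, $\rho^*$, $\mu$ and $\|u\|_4$, with the following property. Let $v\in L^\infty(\R;L^2)\cap L^2(\R;H^1)$ be divergence-free, and let
\begin{equation}\label{lin}
\pa_t(\rho v)+\dive(\rho v\otimes u)-\dive\bigl(\mu(\rho)\cM(v)\bigr)+\rho v+\na\pi=f+\dive E
\end{equation}
on $\R\times\R^2$, with $f\in L^2$ and $E\in L^2\cap L^p$. Then
\begin{equation}\label{mey}
\|v\|_p+\|\na v\|_p+\sup_{\sigma>0}\sigma^{-1/2}\|\dd_\sigma v\|_p\le C(\|f\|_2+\|E\|_p).
\end{equation}
Moreover
\begin{equation}\label{energy}
\iint\mu(\rho)\cM(v):\na v+\rho|v|^2=\iint f\cdot v-E:\na v .
\end{equation}
\end{prop}

\begin{proof}
Let $\cD$ be the space of divergence-free fields in $\bigcap_nH^n(\R^3)$. For $v,w\in\cD$ we set
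\[
B(v,w)=\iint\rho D_tv\cdot w,\qquad
\mathfrak a(v,w)=B(v,w)+\iint\mu(\rho)\cM(v):\na w+\rho v\cdot w .
\]
By the continuity equation, $B$ is antisymmetric.

\smallskip
\noindent{\it Step 1: boundedness.} Let $v_s=e^{-sA}v$ and $w_s=e^{-sA}w$. Differentiating $B(v_s,w_s)$ in $s$ and using the antisymmetry, we find
\begin{equation}\label{B}
B(v,w)=\int_0^\infty\!\!\iint\rho\,\bigl(D_tv_s\cdot Aw_s-D_tw_s\cdot Av_s\bigr)\,ds .
\end{equation}
The $L^2(ds)$ norms of $Av_s$, $\pa_tv_s$ and $\na v_s$ are $\cS(A^{1/2}v)$, $\cS(A^{-1/2}\pa_tv)$ and $\cS(A^{-1/2}\na v)$. For $\frac32\le q\le3$, Lemma \ref{lemA} bounds the first two in $L^q$ by $C\|A^{1/2}v\|_q$, and gives
\begin{equation}\label{conv}
\bigl\||u|\,\cS(A^{-1/2}\na v)\bigr\|_q\lesssim\|u\|_4\|A^{-1/2}\na v\|_{q^*}\lesssim\|u\|_4\|\na v\|_q .
\end{equation}
Hence $|\mathfrak a(v,w)|\lesssim\|A^{1/2}v\|_q\|A^{1/2}w\|_{q'}$. The formula
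\[
\langle\cT\phi,\psi\rangle=\mathfrak a(A^{-1/2}\phi,A^{-1/2}\psi)
\]
thus defines an operator $\cT$ which is bounded on $L^q_{\rm div}$ for $\frac32\le q\le3$.

\smallskip
\noindent{\it Step 2: coercivity.} Let $\cH$ be the Hilbert transform in time, with symbol $i\,\mathrm{sgn}\,\xi_0$, and take $w=\cH v$. Then
\[
\pa_tv_s=Aw_s-(1-\D)w_s,\qquad -\pa_tw_s=Av_s-(1-\D)v_s .
\]
We obtain the pointwise identity
\[
\pa_tv_s\cdot Aw_s-\pa_tw_s\cdot Av_s=|Av_s|^2+|Aw_s|^2-(1-\D)v_s\cdot Av_s-(1-\D)w_s\cdot Aw_s ,
\]
which can be multiplied by the rough weight $\rho$. By Plancherel's theorem,
\[
\int_0^\infty\|Av_s\|_2^2\,ds=\tfrac12\|A^{1/2}v\|_2^2,\qquad\int_0^\infty\|(1-\D)v_s\|_2^2\,ds\le\tfrac12\|v\|_{L^2(H^1)}^2,
\]
and the same holds for $w$. Using \eqref{B} and \eqref{conv}, we get
\begin{equation}\label{coer}
B(v,\cH v)\ge\rho_*\|A^{1/2}v\|_2^2-C\|v\|_{L^2(H^1)}\|A^{1/2}v\|_2 .
\end{equation}
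On the other hand, $B(v,v)=0$ and Korn's identity give $\mathfrak a(v,v)\gtrsim\|v\|^2_{L^2(H^1)}$. For small $\theta>0$ it follows that $\mathfrak a(v,v+\theta\cH v)\gtrsim\|A^{1/2}v\|_2^2$. Since $1+\theta\cH$ is invertible and commutes with $A$, the Lax-Milgram lemma shows that $\cT$ is invertible on $L^2_{\rm div}$. We take $p$ from Lemma \ref{sneiberg}.

\smallskip
\noindent{\it Step 3: the solution $v$ satisfies $A^{1/2}v\in L^2$.} In this step the constants may depend on $v$, $f$ and $E$. We first prove the classical time translation estimate, as in \cite{Sim}. Note that $v\in L^4$, so that $\pa_t\PP(\rho v)\in L^2(\R;H^{-1})$. With $\phi=\dd_\sigma v(t)$,
\[
\int\rho(t)|\phi|^2\,dx=\int\dd_\sigma(\rho v)(t)\cdot\phi\,dx-\int\dd_\sigma\rho(t)\,v(t-\sigma)\cdot\phi\,dx .
\]
By the two equations, the right-hand side is at most
\[
\|\phi\|_{H^1}\int_{t-\sigma}^t\|\pa_t\PP(\rho v)\|_{H^{-1}}\,d\tau+\rho^*\|\na(v(t-\sigma)\cdot\phi)\|_{L^{4/3}}\int_{t-\sigma}^t\|u\|_{L^4}\,d\tau .
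\]
We integrate in $t$ and use H\"older's inequality, with exponents $(2,2)$ and $(\frac43,4)$. This gives $\|\dd_\sigma v\|_2^2\lesssim\sigma$. Together with $v\in L^2(H^1)$, it implies
\[
\iint_{1+|\xi_0|+|\xi|^2\ge\lambda}|\widehat v|^2\lesssim\lambda^{-1}\qquad(\lambda>0).
\]
Summing over dyadic $\lambda$, we see that $v_\ep=e^{-\ep A}v\in\cD$ satisfies
\[
\|v-v_\ep\|_2\lesssim\ep^{1/2},\qquad\|\pa_tv_\ep\|_2\lesssim\ep^{-1/2}.
\]
Test \eqref{lin} with $w=\cH v_\ep$, which is bounded in $L^2(H^1)$. This gives $|\iint\rho v\cdot D_tw|\lesssim1$. Hence
\[
B(v_\ep,w)=-\iint\rho v_\ep\cdot D_tw\lesssim1+\|v-v_\ep\|_2\|\pa_tw\|_2+\|v-v_\ep\|_4\|u\|_4\|\na w\|_2\lesssim1 .
\]
By \eqref{coer}, $\|A^{1/2}v_\ep\|_2$ is bounded, and so $A^{1/2}v\in L^2$.

\smallskip
\noindent{\it Step 4: conclusion.} Now $A^{1/2}v_\ep\to A^{1/2}v$ in $L^2$, and $v_\ep\to v$ in $L^2\cap L^4$. Equation \eqref{lin} therefore reads
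\[
\cT A^{1/2}v=A^{-1/2}\PP(f+\dive E).
\]
Pairing it with $A^{1/2}v$ gives \eqref{energy}. By Lemma \ref{lemA}, the right-hand side belongs to $L^2\cap L^p$, and its $L^p$ norm is at most $C(\|f\|_2+\|E\|_p)$. Lemma \ref{sneiberg} gives the same bound for $\|A^{1/2}v\|_p$, and \eqref{mey} follows from Lemma \ref{lemA}.
\end{proof}

\begin{lem}\label{decay}
Under \eqref{loc}, we have $\|u(t)\|_{L^2}\lesssim(1+t)^{-1/2}$.
\end{lem}

\begin{proof}
For $\zeta\in C_c^\infty(0,\infty)$, the field $v=\zeta u$ solves \eqref{lin} with $f=(\zeta+\zeta')\rho u$ and $E=0$. We apply \eqref{energy} and polarize in $\zeta$. This shows that $\cE(t)=\int\rho|u|^2\,dx$ agrees almost everywhere with an absolutely continuous function, and that
\[
\cE'=-2\int\mu(\rho)\cM(u):\na u\,dx\le-2\Bigl(\min_{[\rho_*,\rho^*]}\mu\Bigr)\|\na u\|_{L^2}^2 .
\]
Take $\bar\rho=1$ and $\bar u=0$ in Lemma \ref{duh}. Since $\|\rho(t)-1\|_{L^2}$ is constant, we have $\|g\|_{L^1}\lesssim1$ and $\|F\|_{L^1}\lesssim\|\na u\|_{L^2}+\cE$. The Fourier transform of \eqref{duh1} gives
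\[
|\widehat u(t,\xi)|\lesssim1+|\xi|\bigl(\sqrt t+I(t)\bigr),\qquad I(t)=\int_0^t\cE\,d\tau .
\]
Splitting the frequencies at $|\xi|^2\approx\vartheta(t)$, we obtain for any positive function $\vartheta$
\[
\cE'+\vartheta\cE\lesssim\vartheta^2+\vartheta^3(t+I^2).
\]
First take $\vartheta=3/((t+e)\ln(t+e))$ and use $I\lesssim t$. Then $(\ln^3(t+e)\,\cE)'\lesssim(t+e)^{-1}$, so $\cE(t)\to0$. Hence $y(t)=I(t)/(1+t)\to0$ as well. Next take $\vartheta=2/(1+t)$, which gives
\begin{equation}\label{dec}
\cE(t)\lesssim(1+t)^{-1}+(1+t)^{-2}\int_0^t(1+\tau)y(\tau)^2\,d\tau .
\end{equation}
Let $\Phi(t)=\sup_{\tau\le t}(1+\tau)^{3/4}\cE(\tau)$. Then $y(\tau)\le4\Phi(\tau)(1+\tau)^{-3/4}$, and $y(\tau)\le\ep$ for large $\tau$. So \eqref{dec} yields $\Phi(t)\le C_\ep+C\ep\Phi(t)$ for every $\ep>0$, and $\Phi$ is bounded. Inserting $y\lesssim(1+\tau)^{-3/4}$ in \eqref{dec} gives $\cE(t)\lesssim(1+t)^{-1}$.
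\end{proof}

For the rest of the paper we fix the exponent $p$ of Proposition \ref{meyers}, and we set $\al=1-\frac2p$ and $\ka=\frac\al p$. Thus $2\ka<\al$. We also set
\[
N(t)=\|\na u(t)\|_{L^p},\qquad b(t)=\|u(t)\|_{L^\infty},\qquad\omega_\sigma(t)=\|\dd_\sigma u(t)\|_{L^\infty}.
\]
We shall use the inequalities
\begin{equation}\label{morrey}
|f(x)-f(y)|\lesssim|x-y|^\al\|\na f\|_{L^p},\qquad\|f\|_{L^\infty}\lesssim\|f\|_{L^p}^\al\|\na f\|_{L^p}^{1-\al}.
\end{equation}

\begin{prop}\label{bounds}
Let $0<T\le\infty$, and assume \eqref{loc} if $T=\infty$. Then
\begin{equation}\label{bd}
N\in L^1\cap L^p(0,T),\qquad b\in L^2\cap L^p(0,T),\qquad\|\omega_\sigma\|_{L^1\cap L^p(0,T)}\lesssim\sigma^\ka+\sigma .
\end{equation}
Let $u_L(t)=e^{t\D}u_0$ for $t\ge0$ and $u_L=0$ for $t<0$. If $T<\infty$, then also
\begin{equation}\label{half}
\|\dd_\sigma(u-u_L)\|_{L^p((-\infty,T)\times\R^2)}\lesssim\sigma^{1/2}.
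\end{equation}
\end{prop}

\begin{proof}
By the triangle inequality, it is enough to bound $\omega_\sigma$ for $\sigma\le1$.

Let $T<\infty$, and let $\zeta\in C_c^\infty(\R)$ be equal to $1$ on $[0,T]$. The field $v=\zeta(u-u_L)$ solves \eqref{lin} with
\[
f=(\zeta+\zeta')\rho(u-u_L)-\zeta\rho(\D u_L+u\cdot\na u_L),\qquad E=\zeta\mu(\rho)\cM(u_L).
\]
Since $u_0\in H^1$, we have $\zeta\D u_L\in L^2$ and $\zeta\na u_L\in L^2\cap L^4$. So \eqref{mey} applies, and gives \eqref{half} and $u\in L^p(0,T;W^{1,p})$. We also have $\|u_L(t)\|_{L^p}\lesssim1$ and $\|(e^{\sigma\D}-1)u_0\|_{L^p}\lesssim\sigma^{1/p}$. Hence $\|\dd_\sigma u\|_{L^p((0,T)\times\R^2)}\lesssim\sigma^{1/p}$, and \eqref{bd} follows from \eqref{morrey}.

Let $T=\infty$. For $\lambda\ge4$, the pair
\[
\rho^\lambda(t,x)=\rho(\lambda t,\sqrt\lambda x),\qquad u^\lambda(t,x)=\sqrt\lambda\,u(\lambda t,\sqrt\lambda x)
\]
is a weak solution with the same density bounds and $\|u^\lambda\|_4=\|u\|_4$. Proposition \ref{meyers} holds for it with the same $p$ and $C$. We apply it to $\zeta u^\lambda$, where $\zeta\in C_c^\infty(\frac12,4)$ is equal to $1$ on $[\frac34,2]$. By Lemma \ref{decay}, the right-hand side of \eqref{mey} is $O(\lambda^{-1/2})$. We use \eqref{morrey} and return to the original variables. For $1\le q\le p$ and $\sigma\le1$, we find
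\begin{gather*}
\|N\|_{L^q(\lambda,2\lambda)}\lesssim\lambda^{\frac1q+\frac1p-\frac32},\qquad\|b\|_{L^q(\lambda,2\lambda)}\lesssim\lambda^{\frac1q-1},\\
\|\omega_\sigma\|_{L^q(\lambda,2\lambda)}\lesssim\lambda^{\frac1q-1}(\sigma/\lambda)^{\al/2}.
\end{gather*}
Since $p>2$, summation over dyadic $\lambda$ gives \eqref{bd}.
\end{proof}

By \eqref{bd} and Carath\'eodory's theorem, at least one trajectory defined on $[0,T)$ passes through each point of $[0,T)\times\R^2$.

\section{The Proof of Theorem \ref{thm2}}

Let $\ga$ be a trajectory on $[0,T)$, and let $\Lambda\ge1$ and $\delta\ge0$. We say that $(H_{\Lambda,\delta})$ holds along $\ga$ if there is $\bar\rho\in[\rho_*,\rho^*]$ such that, for all $t<T$ and almost all $y\in\R^2$,
\[
|\rho(t,y)-\bar\rho|\le\Lambda\bigl(|y-\ga(t)|+\delta\bigr).
\]
This condition says nothing on the behavior of $\rho$ at scales smaller than $\delta$. The transport equation derives it from a bound on the strain.

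For $a\in U$, let $L(a)$ be the least $L\ge1$ such that $|\rho_0(a')-\rho_0(a)|\le L|a'-a|$ for almost all $a'\in\R^2$. The function $L$ is locally bounded on $U$.

\begin{lem}\label{transport}
Let $\ga$ start from $a\in U$, and let $G_\delta(\ga)\le G<\infty$. For every trajectory $\tilde\ga$ and all $s,t\in[0,T)$,
\begin{equation}\label{gron}
|\tilde\ga(t)-\ga(t)|+\delta\le e^G\bigl(|\tilde\ga(s)-\ga(s)|+\delta\bigr).
\end{equation}
Moreover $(H_{\Lambda,\delta})$ holds along $\ga$ with $\Lambda=L(a)e^G$.
\end{lem}

\begin{proof}
We have $|\tilde\ga'-\ga'|\le V^\ga_\delta(|\tilde\ga-\ga|+\delta)$, so \eqref{gron} is Gronwall's inequality. Take $\tilde\ga=X(\cdot,a')$. By \eqref{DL}, for almost every $a'$,
\[
|\rho(t,X(t,a'))-\rho_0(a)|\le L(a)|a'-a|\le L(a)e^G\bigl(|X(t,a')-\ga(t)|+\delta\bigr).
\]
The claim follows because $X(t,\cdot)$ preserves the measure.
\end{proof}

The momentum equation gives the converse implication, with a gain at high frequencies.

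\begin{prop}\label{key}
There are an absolute constant $C_1\ge2$ and a function $h\in L^1(0,T)$ with the following property. If $(H_{\Lambda,\delta})$ holds along a trajectory $\ga$, then for every integer $j\ge0$ and almost every $t$,
\begin{equation}\label{keyest}
V^\ga_\delta(t)\le C_1V^\ga_{2^{-j}}(t)+\Lambda2^{-j\ka}h(t).
\end{equation}
The function $h$ and the exceptional set of times do not depend on $\ga$, $\Lambda$, $\delta$ or $j$.
\end{prop}

\begin{proof}
{\it Step 1: the dyadic blocks.} Fix $k\ge0$ and $(t,x)$, and put
\[
d=|x-\ga(t)|+\delta+2^{-k}.
\]
We apply Lemma \ref{duh} with the constant $\bar\rho$ of $(H_{\Lambda,\delta})$ and with $\bar u=u(t,x)$. Let $\tau=t-\sigma$ with $\sigma\ge0$. Since $b\in L^2$, we have $|\ga(t)-\ga(\tau)|\lesssim\sqrt\sigma$. Hence
\begin{align*}
|\rho(\tau,y)-\bar\rho|+|\mu(\rho(\tau,y))-\mu(\bar\rho)|&\lesssim\Lambda d\,(1+2^k|y-x|)(1+2^k\sqrt\sigma),\\
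|u(\tau,y)-\bar u|&\lesssim N(\tau)|y-x|^\al+\omega_\sigma(t).
\end{align*}
H\"older's inequality gives
\[
\cK_k\bigl[(1+2^k|\cdot-x|)f\bigr](x)\lesssim2^{2k/p}\|f\|_{L^p}=2^{k(1-\al)}\|f\|_{L^p}.
\]
We infer from \eqref{gF} that
\begin{align*}
\cK_k[g(\tau)](x)&\lesssim\Lambda d\,(1+2^k\sqrt\sigma)\bigl(2^{-k\al}N(\tau)+\omega_\sigma(t)\bigr),\\
2^{-k}\cK_k[F(\tau)](x)&\lesssim\Lambda d\,(1+2^k\sqrt\sigma)2^{-k\al}N(\tau)+2^{-k}b(\tau)\bigl(2^{-k\al}N(\tau)+\omega_\sigma(t)\bigr),\\
\cK_k[\rho_0u_0](x)&\lesssim2^{k(1-\al)}\le d\,2^{-k\al}4^k .
\end{align*}
Since $2^{-k}\le\Lambda d$, the left-hand side of \eqref{duh2} is at most $C\Lambda d\,h_k(t)$, where
\begin{multline*}
h_k(t)=2^{-k\al}\bigl(N(t)+4^ke^{-c4^kt}\bigr)\\
+\int_0^\infty4^ke^{-c4^k\sigma}\bigl(1+b(t-\sigma)\bigr)\bigl(2^{-k\al}N(t-\sigma)+\omega_\sigma(t)\bigr)\,d\sigma .
\end{multline*}
By \eqref{bd} and the Cauchy-Schwarz inequality,
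\[
\|h_k\|_{L^1(0,T)}\lesssim2^{-k\al}+\int_0^\infty4^ke^{-c4^k\sigma}(\sigma^\ka+\sigma)\,d\sigma\lesssim4^{-k\ka}.
\]
So $h_*=\sum_{k\ge0}2^{k\ka}h_k$ belongs to $L^1(0,T)$, and for all $k\ge0$ and all $x$,
\begin{equation}\label{block}
|\D_ku(t,x)|+2^{-k}|\na\D_ku(t,x)|\lesssim\Lambda2^{-k\ka}h_*(t)\bigl(|x-\ga(t)|+\delta+2^{-k}\bigr).
\end{equation}

\smallskip
\noindent{\it Step 2: summation.} Let $r=|y-\ga(t)|>0$ and $V=V^\ga_{2^{-j}}(t)$. If $r\ge2^{-j}$, then $|u(t,y)-u(t,\ga(t))|\le2Vr$ by definition.

Let $r<2^{-j}$, and write $u=S_ju+\sum_{k\ge j}\D_ku$. The kernel of $\na S_j$ has mean zero, so we may replace $u(t)$ by $u(t)-u(t,\ga(t))$ in $\na S_ju$. This gives $|\na S_ju(t)|\le C_1V$ on the ball $B(\ga(t),2^{-j})$, with an absolute constant $C_1$. For $k\ge j$ we claim that
\[
|\D_ku(t,y)-\D_ku(t,\ga(t))|\lesssim\Lambda2^{-k\ka}h_*(t)(r+\delta).
\]
If $2^{-k}\le r$, this follows from the bound \eqref{block} on $\D_ku$. If $2^{-k}>r$, the bound on $\na\D_ku$ gives the factor $r2^k(\delta+2^{-k})\le\delta+r$. We sum over $k\ge j$ and divide by $r+\delta$. This proves \eqref{keyest}, with $h$ a multiple of $h_*$.
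\end{proof}

We now combine the two implications. A bound on the strain at one small scale propagates to all smaller scales.

\begin{prop}\label{eps}
There is a constant $C_2$ with the following property. Let $\ga$ start from $a\in U$. Assume that for some integer $j\ge0$,
\begin{equation}\label{epshyp}
G_{2^{-j}}(\ga)\le G\qquad\text{and}\qquad2^{j\ka}\ge C_2L(a)e^{C_1G}.
\end{equation}
Then $G_0(\ga)\le C_1G+1$.
\end{prop}

\begin{proof}
Take $C_2=2e\|h\|_{L^1(0,T)}$. We show by induction that $G_\delta(\ga)\le C_1G+1$ for $\delta=2^{-j},2^{-j-1},\dots$. This is true for $\delta=2^{-j}$. Suppose that it is true for some $\delta$. By Lemma \ref{transport}, $(H_{\Lambda,\delta})$ holds with $\Lambda=L(a)e^{C_1G+1}$. Then $(H_{2\Lambda,\delta/2})$ holds too. Proposition \ref{key} and \eqref{epshyp} give
\[
G_{\delta/2}(\ga)\le C_1G+2\Lambda2^{-j\ka}\|h\|_{L^1}\le C_1G+1 .
\]
The induction is complete, and we let $\delta\to0$ by monotone convergence.
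\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
{\it The criterion.} Set $c_0=\ka/C_1$. Suppose that $G_r(\ga)\le\theta|\ln r|$ for arbitrarily small $r$, with $\theta<c_0$. Choose $j$ with $r\le2^{-j}<2r$. Then $G_{2^{-j}}(\ga)\le\theta(j+1)\ln2$, and \eqref{epshyp} holds once $j$ is large. This proves (1).

\smallskip
\noindent{\it Openness.} Let $a\in\cO$, and let $\ga$ start from $a$ with $G_0(\ga)\le G$. Choose $r_*\le1$ and $L$ such that $B(a,r_*)\subset U$ and $L(\cdot)\le L$ on this ball. Let $j\ge0$ be the least integer with $2^{j\ka}\ge C_2Le^{2C_1G}$, and set
\begin{equation}\label{radius}
r_a=\min\bigl(r_*,2^{-j}e^{-G}\bigr).
\end{equation}
Let $\tilde\ga$ be any trajectory starting in $B(a,r_a)$. By \eqref{gron}, $|\tilde\ga-\ga|\le2^{-j}$ on $[0,T)$. Hence
\[
|u(t,y)-u(t,\tilde\ga)|\le V_0^\ga\bigl(|y-\ga|+|\tilde\ga-\ga|\bigr)\le2V_0^\ga\bigl(|y-\tilde\ga|+2^{-j}\bigr),
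\]
that is, $G_{2^{-j}}(\tilde\ga)\le2G$. Proposition \ref{eps} gives
\begin{equation}\label{unif}
G_0(\tilde\ga)\le2C_1G+1 .
\end{equation}
Thus $B(a,r_a)\subset\cO$, and $\cO$ is open.

\smallskip
\noindent{\it Full measure.} We follow \cite{CC}. Fix $q\in(2,p)$. Morrey's inequality on the ball $B(x,2|y-x|)$ gives, for all $x$ and $y$,
\[
|u(t,y)-u(t,x)|\le|y-x|\,M(t,x),\quad M(t,x)=C\sup_{R>0}\Bigl(R^{-2}\!\!\int_{B(x,R)}\!\!|\na u(t)|^q\Bigr)^{1/q}.
\]
By the maximal theorem, $\|M(t)\|_{L^p}\lesssim N(t)$. Set $\Gamma(a)=\int_0^TM(t,X(t,a))\,dt$. Since the flow preserves the measure,
\begin{equation}\label{Gamma}
G_0(X(\cdot,a))\le\Gamma(a)\ \text{ for almost every }a,\qquad\|\Gamma\|_{L^p}\lesssim\|N\|_{L^1(0,T)}<\infty .
\end{equation}
Therefore $|U\setminus\cO|=0$, and (2) is proved.

\smallskip
\noindent{\it The flow.} By \eqref{gron} with $\delta=0$, a trajectory which meets $\ga$ at some time coincides with $\ga$. So exactly one trajectory starts from each point of $\cO$. It agrees with the DiPerna-Lions flow for almost every starting point, and we still call it $X(\cdot,a)$. The maps $X(t,\cdot)$ are injective on $\cO$.

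Let $0<r\le r_a$ and $|y-X(t,a)|<e^{-G}r$. By \eqref{gron}, a trajectory through $(t,y)$ starts in $B(a,r)$. Thus
\begin{equation}\label{ball}
B\bigl(X(t,a),e^{-G}r\bigr)\subset X\bigl(t,B(a,r)\bigr)\qquad\text{for all }t\in[0,T).
\end{equation}
This shows that $X(t,\cdot)$ is an open map and that $\cR$ is open.

By \eqref{unif} and \eqref{gron}, $X(t,\cdot)$ is bi-Lipschitz on $B(a,r_a)$, uniformly in $t$. By \eqref{DL}, $\rho(t)$ agrees almost everywhere on $X(t,\cO)$ with $\rho_0\circ X(t,\cdot)^{-1}$. This representative is continuous on $\cR$, and it satisfies the second bound in \eqref{lip}.

Finally, $(H_{\Lambda,0})$ holds with $\Lambda=Le^{2C_1G+1}$ along all trajectories $\tilde\ga$ starting in $B(a,r_a)$. By \eqref{morrey}, $V_1^{\tilde\ga}\lesssim N$. So \eqref{keyest} with $j=0$ gives
\[
\|\na u(t)\|_{L^\infty(X(t,B(a,r_a)))}\lesssim\sup_{\tilde\ga}V^{\tilde\ga}_0(t)\lesssim N(t)+\Lambda h(t).
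\]
The right-hand side is integrable on $(0,T)$. Covering $K$ by finitely many such balls, we obtain \eqref{lip}.
\end{proof}

\section{The Proof of Theorem \ref{thm3}}

The set $\cR\cup((-\infty,0)\times\cO)$ is open in $(-\infty,T)\times\R^2$. We call a bounded cylinder $(t_1,t_2)\times B$ \emph{admissible} if its closure lies in this set. If $t_1\le0<t_2$, the data are then smooth near $\overline B$. We shall prove the following statement for every $s$.

\smallskip
\noindent$(P_s)$\quad{\it For every admissible cylinder $(t_1,t_2)\times B$ and every $\psi\in C_c^\infty(B)$, we have $\psi u\in L^p(t_1,t_2;\cC^s)$.}
\smallskip

By Proposition \ref{bounds}, $(P_\al)$ holds.

\begin{lem}\label{rhoreg}
If $s\ge\al$ is not an integer and $(P_s)$ holds, then $\psi\rho$ and $\psi\mu(\rho)$ belong to $L^\infty(t_1,t_2;W^{1,\infty}\cap\cC^s)$ on every admissible cylinder.
\end{lem}

\begin{proof}
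For $s<1$ this is contained in Theorem \ref{thm2}. Let $s>1$, let $B'$ be a closed ball in $\cO$, and let $T'<T$. The tube $\{(t,X(t,a)):0\le t\le T',\ a\in B'\}$ is compact in $\cR$. By $(P_s)$, the velocity agrees near this tube with a compactly supported field in $L^1(0,T';\cC^s)$. The flow of such a field and its inverse are of class $\cC^s$, uniformly in time. This flow agrees with $X$ on $B'$. Since $\rho=\rho_0\circ X^{-1}$ and $\rho_0$ is smooth on $U$, the lemma follows by a covering argument.
\end{proof}

\begin{prop}\label{boot}
If $s\ge\al$ is not an integer and $(P_s)$ holds, then $(P_{s+\ka})$ holds.
\end{prop}

\begin{proof}
Let $(t_1,t_2)\times B_{4R}$ be admissible, where $B_r$ denotes the ball of radius $r$ with a fixed center. Let $\eta>0$ and $J=(t_1+\eta,t_2)\cap(0,\infty)$. We shall prove that
\begin{equation}\label{goal}
\bigl\|\D_ku\bigr\|_{L^p(J;L^\infty(B_{2R}))}\lesssim2^{-k(s+2\ka)}\qquad(k\ge0).
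\end{equation}
Take $\psi\in C_c^\infty(B_{4R})$ equal to $1$ on $B_{3R}$. Set $\tilde\rho=\psi\rho$, $\tilde\mu=\psi\mu(\rho)$ and $\tilde u=\psi u$. Let $Z(\tau)=\|\tilde u(\tau)\|_{\cC^s}$ on $(t_1,t_2)$, and $Z=0$ elsewhere, so that $Z\in L^p$.

Fix $t\in J$ and $x\in B_{2R}$. We apply \eqref{duh2} with $\bar\rho=\rho(t,x)$ and $\bar u=u(t,x)$. For $\tau=t-\sigma\in(t_1,t]$, we compare $g$ and $F$ with
\[
\tilde g=(\tilde\rho-\bar\rho)(\tilde u-\bar u),\qquad\tilde F=(\tilde\mu-\mu(\bar\rho))\cM(\tilde u)-\tilde\rho(\tilde u-\bar u)\otimes\tilde u .
\]

\smallskip
\noindent{\it The local terms.} On the cylinder, $\na\rho$ is bounded and $|\pa_t\rho|\lesssim b\in L^2$. Hence, for all $y\in\R^2$,
\begin{align*}
|\tilde\rho(\tau,y)-\bar\rho|+|\tilde\mu(\tau,y)-\mu(\bar\rho)|&\lesssim|y-x|+\sqrt\sigma,\\
|\tilde u(\tau,y)-\bar u|&\lesssim Z(\tau)|y-x|^\al+\omega_\sigma(t).
\end{align*}
By Lemmas \ref{prod} and \ref{rhoreg},
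\begin{align*}
\D_k\tilde g&=(\tilde\rho-\bar\rho)\D_k\tilde u+(\tilde u-\bar u)\D_k\tilde\rho+O\bigl(2^{-k(s+\al)}Z\bigr),\\
\D_k\bigl((\tilde\mu-\mu(\bar\rho))\cM(\tilde u)\bigr)&=(\tilde\mu-\mu(\bar\rho))\D_k\cM(\tilde u)+O\bigl(2^{-k(s+\al-1)}Z\bigr).
\end{align*}
The tame product estimate in $\cC^s$ gives
\[
\|\tilde\rho(\tilde u-\bar u)\otimes\tilde u(\tau)\|_{\cC^s}\lesssim(b(\tau)+b(t))Z(\tau).
\]
Combining these bounds, we obtain
\begin{align}
\cK_k[\D_k\tilde g(\tau)](x)&\lesssim2^{-ks}\bigl((1+2^k\sqrt\sigma)2^{-k\al}Z(\tau)+\omega_\sigma(t)\bigr),\label{l1}\\
2^{-k}\cK_k[\D_k\tilde F(\tau)](x)&\lesssim2^{-ks}\bigl((1+2^k\sqrt\sigma)2^{-k\al}+2^{-k}(b(\tau)+b(t))\bigr)Z(\tau).\label{l2}
\end{align}
The kernel $4^ke^{-c4^k\sigma}$ has norm $O(1)$ in $L^1(\R^+)$ and $O(4^{k/p})$ in $L^{p'}(\R^+)$. By Young's and H\"older's inequalities,
\begin{equation}\label{young}
\Bigl\|\int_0^\infty4^ke^{-c4^k\sigma}\bigl(b(t-\sigma)+b(t)\bigr)Z(t-\sigma)\,d\sigma\Bigr\|_{L^p(J)}\lesssim4^{k/p}\|b\|_{L^p}\|Z\|_{L^p}.
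\end{equation}
Note that $2^{-k}4^{k/p}=2^{-k\al}$. By \eqref{bd} and \eqref{l1}--\eqref{young}, the contribution of $\tilde g$ and $\tilde F$ to \eqref{duh2} is bounded, uniformly in $x\in B_{2R}$, by a function of $t$ whose $L^p(J)$ norm is at most
\[
C2^{-ks}\bigl(2^{-k\al}+4^{-k\ka}\bigr)\lesssim2^{-k(s+2\ka)}.
\]

\smallskip
\noindent{\it The remaining terms.} For $\tau>t_1$, the differences $g-\tilde g$ and $F-\tilde F$ vanish on $B_{3R}$, so the decay of the kernel of $\cK_k$ provides any negative power of $2^k$. For $\tau\le t_1$ we have $\sigma\ge\eta$, and the exponential in \eqref{duh2} does the same. For every $m$, these terms thus contribute at most $C_m2^{-km}$ times
\[
b(t)+\int_0^\infty4^ke^{-c4^k\sigma}\Bigl(N(t-\sigma)+\bigl(1+b(t-\sigma)\bigr)\bigl(b(t-\sigma)+b(t)\bigr)\Bigr)\,d\sigma .
\]
As in \eqref{young}, the $L^p(J)$ norm of this function is $O(4^{k/p})$.

The initial term in \eqref{duh2} is also $O(2^{-km})$ for every $m$. Indeed, if $t_1>0$, then $t\ge\eta$. If $t_1\le0$, then $\rho_0u_0\in L^p$ is smooth near $\overline{B_{4R}}$. This proves \eqref{goal}.

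\smallskip
\noindent{\it Conclusion.} By \eqref{goal}, the function
\[
Z_1(t)=b(t)+\sum_{k\ge0}2^{k(s+\ka)}\|\D_ku(t)\|_{L^\infty(B_{2R})}
\]
belongs to $L^p(J)$. Writing $\D_k=\tilde\D_k\D_k$ and using the decay of the kernel of $\tilde\D_k$, we get $|\pa^\beta\D_ku(t)|\lesssim2^{k(|\beta|-s-\ka)}Z_1(t)$ on $B_R$ for every $\beta$. These bounds imply that $\|\psi_1u(t)\|_{\cC^{s+\ka}}\lesssim Z_1(t)$ for $\psi_1\in C_c^\infty(B_R)$. Recall that $u=0$ for $t<0$. The closure of any admissible cylinder is covered by finitely many sets of the form $(t_1+\eta,t_2)\times B_R$, so $(P_{s+\ka})$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Since $(P_s)$ implies $(P_{s'})$ for $s'<s$, we can iterate Proposition \ref{boot} while avoiding the integers. So $(P_s)$ holds for every $s$. By Lemma \ref{rhoreg}, all space derivatives of $\rho$ are locally bounded on $\cR$. As $\rho$ is continuous on $\cR$, they are continuous by interpolation.

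For the velocity, take an admissible cylinder and a cutoff $\psi$, and set $v=\psi(u-u_L)$. The field $u_L$ is smooth on the part of the closed cylinder where $t\ge0$. Hence $v\in L^p(t_1,t_2;W^{m,p})$ for every $m$. Interpolating with \eqref{half}, we get for every $m$ and every $\theta<\frac12$
\[
\|\dd_\sigma v\|_{L^p(t_1+\sigma,t_2;W^{m,p})}\lesssim\sigma^\theta .
\]
Since $p>2$, we may take $\theta>\frac1p$. The Besov embedding in the time variable then shows that $v$ is continuous with values in $W^{m,p}$, for every $m$. So all space derivatives of $u$ are continuous on $\cR$.
\end{proof}

\section{Application: the singular set and density patches}

\begin{proof}[Proof of Theorem \ref{thm1}]
We apply Theorems \ref{thm2} and \ref{thm3} with $U=\R^2$ and $T=\infty$, and we set $\Sigma=\R^2\setminus\cO$. The sets $\Sigma_t$ are closed, and $\Sigma_0=\Sigma$. Parts (2) and (3) and the uniqueness of trajectories follow at once.

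Since $\rho_0\in W^{1,\infty}$, the function $L$ is bounded on $\R^2$, and we may take $r_*=1$ in \eqref{radius}. For almost every $a$ we may take $G=\Gamma(a)$, by \eqref{Gamma}. Then \eqref{radius} and \eqref{ball} give a constant $C_3$ such that, for almost every $a$ and all $t\ge0$,
\[
\dist\bigl(X(t,a),\Sigma_t\bigr)\ge e^{-C_3(1+\Gamma(a))}.
\]
Let $r\le r_0=e^{-2C_3}$. If $\dist(X(t,a),\Sigma_t)\le r$, then $\Gamma(a)\ge|\ln r|/(2C_3)$. The map $X(t,\cdot)$ preserves the measure, so Chebyshev's inequality gives
\[
\bigl|\{x:\dist(x,\Sigma_t)\le r\}\bigr|\le(2C_3)^p\,\|\Gamma\|_{L^p}^p\,|\ln r|^{-p}.
\]
This is \eqref{mink}. Letting $r\to0$ shows that $|\Sigma_t|=0$. Finally, the $r_0$-neighborhood of an unbounded set has infinite measure. So each $\Sigma_t$ is bounded, hence compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Apply Theorem \ref{thm2} with $U=\R^2\setminus\pa D$ and a finite $T>t$. Set
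\[
D_1(t)=X(t,\cO\cap D),\qquad D_2(t)=X(t,\cO\setminus\overline D).
\]
These sets are open and disjoint, and $\rho(t)=\rho_i$ almost everywhere on $D_i(t)$. Their union is $X(t,\cO)$. The preimage of its complement under $X(t,\cdot)$ is contained in the null set $\R^2\setminus\cO$. Since $X(t,\cdot)$ preserves the measure, this complement has measure zero.
\end{proof}

\end{document}
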